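\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Lagrangian subvarieties of abelian varieties]
{Structure of Lagrangian subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Mathematics Subject Classification 14K12, 14C30, 14J42.}

\begin{abstract}
Let $A$ be a complex abelian variety with a holomorphic symplectic
form, and let $Y$ be a Lagrangian subvariety, possibly singular, with
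finite stabilizer. We prove that, up to isogeny, $Y$ is a product of
Lagrangian subvarieties of abelian varieties of Kuga--Satake type.
Consequently, a simple abelian variety has no Lagrangian subvariety
unless its dimension is a power of $2$. For odd $n$, we show that an
abelian $2n$-fold contains an indecomposable Lagrangian subvariety
exactly when it is isogenous to the $n$-th power of a surface. The
restriction on the dimension of a simple abelian variety extends to
smooth coisotropic subvarieties of any codimension greater than $1$.
This extension uses a result on Hodge structures of K3 type, proved in
an appendix.
\end{abstract}

\maketitle

\section{Introduction}
This paper proves a structure theorem for Lagrangian subvarieties of
abelian varieties. We begin with a consequence which takes little
preparation to state. A subvariety $Y$ of an abelian variety $A$ of
dimension $2n$ is \emph{Lagrangian} if $\dim Y=n$ and some holomorphic
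symplectic form $\sigma$ on $A$ vanishes on the smooth locus of $Y$.
Every curve on an abelian surface is Lagrangian, and products of curves
give examples in all even dimensions. The problem is to decide which
abelian varieties contain Lagrangian subvarieties that are not
products, and in particular, which simple abelian varieties contain any
at all.

\begin{Thm}\label{t.simple}
If a simple abelian variety contains a Lagrangian subvariety, then its
dimension is a power of $2$.
\end{Thm}

The powers of $2$ come from Clifford algebras. Let $(T,q)$ be a
rational quadratic space of signature $(2,\rho-2)$, where $\rho\ge2$,
and let $C^+(T)$ be its even Clifford algebra. If $e_1,e_2\in T_\R$
are orthogonal and $q(e_1)=q(e_2)=1$, then $(e_1e_2)^2=-1$. We say that
an abelian variety $A$ is of \emph{Kuga--Satake type} if, for some such
data, $H_1(A,\Q)$ is a $C^+(T)$-module and the complex structure on
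$H_1(A,\R)$ is multiplication by $e_1e_2$. The varieties of
\cite{KS} are obtained by taking the module to be $C^+(T)$ itself.

The \emph{stabilizer} of $Y$ is the group of translations preserving
$Y$. Every Lagrangian subvariety is obtained in a simple way from one
with finite stabilizer (Remark \ref{r.reduction}), so the following
theorem, which is our main result, covers the general case.

\begin{Thm}\label{t.main}
Let $Y$ be a Lagrangian subvariety of $(A,\sigma)$ with finite
stabilizer. There are pairwise $\sigma$-orthogonal abelian subvarieties
$A_1,\dots,A_k$ and Lagrangian subvarieties $Y_i\subset A_i$ such that:
\begin{enumerate}
\item the sum map $A_1\times\dots\times A_k\to A$ is an isogeny, and
$Y=Y_1+\dots+Y_k$;
\item each $A_i$ is of Kuga--Satake type;
\item each $A_i$ is isogenous to a power of an abelian variety whose
dimension is a power of $2$.
\end{enumerate}
\end{Thm}

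Theorem \ref{t.simple} follows at once: a proper subvariety of a simple
abelian variety has finite stabilizer, and simplicity leaves room for
only one factor in (1) and in (3).

Lagrangian surfaces in abelian fourfolds which are not products of
curves were found by Bogomolov and Tschinkel \cite{BT} and by Schoen
\cite{Sch}. Amerik and Campana \cite{AC} reduced the study of
algebraically coisotropic submanifolds of abelian varieties to the
Lagrangian case, and observed that a sufficiently general abelian
variety of dimension greater than $2$ has no Lagrangian submanifold.
That observation does not cover special simple abelian varieties, and
as far as I know, the existence problem for simple abelian varieties
was open in every even dimension from $6$ on. Theorem \ref{t.simple}
settles it in all of these dimensions except $8,16,32,\dots$. In the
remaining dimensions Theorem \ref{t.main} restricts the problem to
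varieties of Kuga--Satake type, but I do not know whether examples
exist.

The proof studies the classes in $H^2(A,\Q)$ whose product with $[Y]$
is zero. It uses the relation between Lefschetz operators and Jordan
algebras found by Looijenga and Lunts \cite{LL}, and Verbitsky's
application of Wirtinger's inequality \cite{Ver}. Spaces of $2$-forms
which give rise to Clifford modules are the $k$-symplectic structures
of \cite{SV}. For other characterizations of Kuga--Satake varieties, in
terms of Hodge structures of K3 type, see \cite{GV} and \cite{Cha}.

Call $Y\subset A$ \emph{indecomposable} if its stabilizer is finite and
it cannot be written as $Y_1+Y_2$ with $Y_i\subset A_i$, where
$A_1,A_2$ are nonzero abelian subvarieties and $A_1\times A_2\to A$ is
an isogeny. In half of the even dimensions, the condition given by
Theorem \ref{t.main} is also sufficient.

\begin{Cor}\label{c.odd}
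Let $n$ be odd. An abelian variety of dimension $2n$ contains an
indecomposable Lagrangian subvariety if and only if it is isogenous to
$B^n$ for some abelian surface $B$.
\end{Cor}

For smooth subvarieties we can go beyond the Lagrangian case. Let $\pi$
be a translation-invariant holomorphic bivector on $A$. A smooth
subvariety is \emph{coisotropic} for $\pi$ if $\pi$ vanishes on each of
its conormal spaces. Every smooth hypersurface is coisotropic. In
contrast with \cite{AC}, we make no assumption on the leaves of the
characteristic foliation.

\begin{Thm}\label{t.coisotropic}
Let $Y$ be a smooth subvariety of codimension $c\ge2$ in a simple
abelian variety of dimension $g$. If $Y$ is coisotropic for a nonzero
bivector $\pi$, then $\pi$ is nondegenerate, $g$ is a power of $2$, and
$4c\ge g+4$.
\end{Thm}

The paper is arranged as follows. Section \ref{s.forms} studies the
$2$-forms which vanish on a Lagrangian subvariety. If there are two
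independent ones, the subvariety splits (Proposition \ref{p.split});
if there is only one, the abelian variety is of Kuga--Satake type
(Proposition \ref{p.clifford}). Section \ref{s.main} deduces Theorem
\ref{t.main}. Section \ref{s.coisotropic} proves Theorem
\ref{t.coisotropic}, using the ampleness of the normal bundle.
Section \ref{s.examples} constructs the examples needed for Corollary
\ref{c.odd}. Section \ref{s.appendix} is an appendix on Hodge
structures; its result is used in Section \ref{s.coisotropic}, and it
also gives a second proof of Theorem \ref{t.simple}.

\medskip

{\em Conventions and notation.} We work over $\C$. Subvarieties are
closed and irreducible, and simple abelian varieties are nonzero. We
write $V=\Lie A$ and $H=H_1(A,\Q)$, so that $H_\C=V\oplus\overline V$
and $H^k(A,\Q)=\Lambda^kH^*$. Cohomology classes on $A$ are identified
with translation-invariant forms. We identify $H_\R$ with $V$, and
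write $I$ for its complex structure. The tangent space to $Y$ at a
smooth point $y$ is a subspace of $V$, denoted $L_y$. Unless otherwise
stated, $\perp$ refers to $\sigma$, and open sets are taken in the
classical topology.

\section{Two-forms vanishing on a Lagrangian subvariety}\label{s.forms}
For a subvariety $Y\subset A$, let $U(Y)\subset\Lambda^2V^*$ be the
space of holomorphic $2$-forms which vanish on the smooth locus of $Y$.
The proof of the main theorem rests on Propositions \ref{p.split} and
\ref{p.clifford}, which treat the cases $\dim U(Y)\ge2$ and
$\dim U(Y)=1$.

\subsection{Tangent spaces and splittings}
The facts in the first lemma are standard. By a \emph{line germ}
through $y$ we mean a germ $t\mapsto y+\exp(tv)$, where $0\ne v\in V$.

\begin{Lemma}\label{l.basic}
Let $Y\subset A$ be a subvariety, and let $Y^0$ be a nonempty open
subset of its smooth locus.
\begin{enumerate}
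\item The space $\bigcap_{y\in Y^0}L_y$ is the Lie algebra of the
stabilizer of $Y$. The space $\sum_{y\in Y^0}L_y$ is the Lie algebra of
the abelian subvariety generated by $Y-Y$.
\item If the stabilizer of $Y$ is finite, then some point of $Y^0$ lies
on no line germ contained in $Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The smooth locus is connected, so by analytic continuation neither
space depends on $Y^0$. A constant vector field is tangent to the
smooth locus exactly when its flow preserves $Y$; this gives the first
assertion. For large $r$, the map $Y^{2r}\to A$ given by
$\sum(y_i-y_i')$ surjects onto the abelian subvariety generated by
$Y-Y$. Generic smoothness gives the second assertion.

(2) If $Y$ contains the line germ through $y$ in direction $v$, then it
contains $y+B$, where $B$ is the Zariski closure of $\exp(\C v)$. This
$B$ is a nonzero abelian subvariety. There are countably many such $B$,
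and for each of them $\{y \mid y+B\subset Y\}$ is a proper Zariski
closed subset of $Y$. These subsets cannot cover $Y^0$.
\end{proof}

\begin{Rem}\label{r.reduction}
Let $Y$ be Lagrangian, translated so that it contains $0$. Let $B$ be
the identity component of its stabilizer, and let $A'$ be the abelian
subvariety it generates. Since $L_y^\perp=L_y$, the lemma gives
$(\Lie A')^\perp=\Lie B$. Hence $\sigma$ induces a symplectic form on
$A'/B$, and $Y$ is the inverse image in $A'$ of a Lagrangian subvarietyof $A'/B$ with finite stabilizer. In particular, if $B=0$ then $Y$
generates $A$.
\end{Rem}

For the rest of this section, $Y$ is a Lagrangian subvariety of
$(A,\sigma)$ with finite stabilizer, and $\dim A=2n>0$.

\begin{Lemma}\label{l.isotropic}
If $W\subset V$ is an isotropic subspace, then $L_y\cap W=0$ for
general $y\in Y$.
\end{Lemma}

\begin{proof}
Suppose not. Choose a small open set $Y^0$ on which $\dim(L_y\cap W)$
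is constant and positive, and lift it to $V$. The projection
$f:Y^0\to V/W^\perp$ has constant rank, because
$$
L_y+W^\perp=(L_y\cap W)^\perp .
$$
After shrinking $Y^0$, the map $f$ is a submersion onto a submanifold.
The image of $df_y$ therefore depends only on $f(y)$, and by the
displayed equality so does $L_y\cap W$.

Take $y_0\in Y^0$ and $0\ne v\in L_{y_0}\cap W$. The constant vector
field $v$ is tangent to $Y$ along the fiber of $f$ through $y_0$.
It is killed by $df$, since $W\subset W^\perp$, so it is tangent to
that fiber. Thus $y_0$ lies on a line germ in $Y$. As $y_0$ was
arbitrary, this contradicts Lemma \ref{l.basic}(2).
\end{proof}

\begin{Prop}\label{p.split}
Suppose that $\dim U(Y)\ge2$. Then there are nonzero
$\sigma$-orthogonal abelian subvarieties $A_1,A_2$, and Lagrangian
subvarieties $Y_i\subset A_i$ with finite stabilizers, such that
$A_1\times A_2\to A$ is an isogeny and $Y=Y_1+Y_2$.
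\end{Prop}

\begin{proof}
Take $\eta\in U(Y)$ not proportional to $\sigma$, and define
$R\in\End V$ by $\eta(u,v)=\sigma(Ru,v)$. Then $R$ is self-adjoint for
$\sigma$, and $RL_y\subset L_y^\perp=L_y$ at every smooth point $y$.
Any polynomial in $R$ has the same two properties.

We claim that $R$ has at least two eigenvalues. Otherwise, since $R$ is
not a scalar, some polynomial $S$ in $R$ satisfies $S\ne0$ and $S^2=0$.
Put $W=\im S$. Then $W^\perp=\ker S\supset W$. For general $y$, Lemma
\ref{l.isotropic} gives $SL_y\subset L_y\cap W=0$. Hence
$L_y\subset W^\perp$, so $W\subset L_y$, and so $W=0$. This
contradiction proves the claim.

Let $V_1$ be one generalized eigenspace of $R$, and let $V_2$ be the
sum of the others. The two projections are polynomials in $R$.
Therefore $V_1$ and $V_2$ are orthogonal symplectic subspaces, and
$L_y$ is the direct sum of the Lagrangian subspaces
$L_y\cap V_i\subset V_i$.

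The conclusion of the proposition is invariant under translation, so we
may assume that $0$ is a smooth point of $Y$. Identify a neighborhood
of $0$ in $A$ with one in $V$. Near $0$, the projection of $Y$ to $V_i$
has constant rank $\frac12\dim V_i$, so its image is a small connected
Lagrangian submanifold $Z_i\subset V_i$. By comparing dimensions, we
see that $Y$ coincides with $Z_1\times Z_2$ near $0$. Shrink the $Z_i$
so that $Z_1\times Z_2$ is open in $Y$.

Let $Y_i$ be the Zariski closure of $Z_i$ in $A$. It is irreducible,
and $Y_1+Y_2=Y$. Choose $z_1\in Z_1$ at which $Y_1$ is smooth. For
every $z_2\in Z_2$, the inclusion $Y_1+z_2\subset Y$ gives
$$
T_{z_1}Y_1\subset L_{z_1+z_2}=T_{z_1}Z_1\oplus T_{z_2}Z_2 .
$$
A vector lying in all the spaces $T_{z_2}Z_2$ is tangent to $Y$ along
an open set, so it is zero by Lemma \ref{l.basic}(1). It follows that
$T_{z_1}Y_1=T_{z_1}Z_1$, so $Y_1$ coincides with $Z_1$ near $z_1$.
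By Lemma \ref{l.basic}(1) again, the abelian subvariety $A_1$ generated
by $Y_1$ satisfies $\Lie A_1\subset V_1$. In the same way, $Y_2$
generates an abelian subvariety $A_2$ with $\Lie A_2\subset V_2$.

Since $Y$ generates $A$, we must have $\Lie A_i=V_i$. Each $Y_i$ is
Lagrangian in $A_i$ because an open subset of it is, and its stabilizer
is contained in that of $Y$.
\end{proof}

\subsection{Cohomology and Clifford modules}
The class $[Y]$ lies in the middle cohomology $H^{2n}(A,\Q)$. Define
$$
T=\{\eta\in H^2(A,\Q)\mid \eta\wedge[Y]=0\}.
$$
Because $[Y]$ is a Hodge class, $T$ is a Hodge substructure of
$H^2(A,\Q)$.

\begin{Lemma}\label{l.hodge}
We have $T^{2,0}=U(Y)$.
\end{Lemma}

\begin{proof}
If $n=1$, both sides equal $H^{2,0}(A)$. In general, a form vanishing
on $Y$ clearly annihilates $[Y]$. Conversely, let $n\ge2$, let
$\eta\in T^{2,0}$, and let $\omega$ be a K\"ahler form. Then
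$\int_Y\eta\wedge\bar\eta\wedge\omega^{n-2}=0$. The integrand is
nonnegative, and it is positive wherever $\eta|_{L_y}\ne0$.
\end{proof}

We will view elements of $\Lambda^2H_\C^*$ as skew-symmetric maps
$H_\C\to H_\C^*$. The next lemma says that $T_\C$ is closed under the
Jordan product (cf.\ \cite{LL}). It is here that we use the fact that
$[Y]$ has middle degree.

\begin{Lemma}\label{l.jordan}
Let $a,b,e\in T_\C$, and suppose that $e$ is invertible.
\begin{enumerate}
\item The form $ae^{-1}b+be^{-1}a$ lies in $T_\C$.
\item If $\tr(e^{-1}a)=0$, then $[Y]$ is fixed by the one-parameter
group $\exp(te^{-1}a)\subset GL(H_\C)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a basis $\xi_i$ of $H_\C^*$, and let $\partial_i$ be the
corresponding contraction operators on $\Lambda^\bullet H_\C^*$. Write
$(a_{ij})$ for the skew matrix of $a$, and set
$$
\varepsilon(a)=\tfrac12\sum a_{ij}\xi_i\xi_j,\qquad
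\iota=\tfrac12\sum (e^{-1})_{ij}\partial_i\partial_j .
$$
Thus $\varepsilon(a)$ is exterior multiplication by $a$. For
$\phi\in\End H_\C^*$, let $D(\phi)$ be its extension to a derivation of
the exterior algebra. From
$[\xi_i,\iota]=\sum_j(e^{-1})_{ij}\partial_j$ we obtain
\begin{equation}\label{e.commutator}
[\varepsilon(a),\iota]=D(ae^{-1})-\tfrac12\tr(ae^{-1}).
\end{equation}
Taking $a=e$, we see that $\varepsilon(e)$ and $\iota$ generate an
action of $\mathfrak{sl}_2$ in which forms of degree $k$ have weight
$k-2n$. The vector $[Y]$ has weight $0$ and is killed by
$\varepsilon(e)$, so it is also killed by $\iota$. Hence the operator
\eqref{e.commutator} kills $[Y]$. Since $ae^{-1}$ is the transpose of
$e^{-1}a$, this proves (2).

The commutator of \eqref{e.commutator} with $\varepsilon(b)$ kills
$[Y]$ as well. It is exterior multiplication by
$D(ae^{-1})b=ae^{-1}b+be^{-1}a$, which proves (1).
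\end{proof}

\begin{Prop}\label{p.clifford}
Suppose that $U(Y)=\C\sigma$. There are a rational quadratic form $q$
on $T$, of signature $(2,\dim T-2)$, and a $\Q$-linear map
$\eta\mapsto\eta^\vee$ from $T$ to the skew-symmetric maps $H^*\to H$,
such that
\begin{equation}\label{e.clifford}
\eta^\vee\eta=q(\eta)\,1_H,\qquad \eta\,\eta^\vee=q(\eta)\,1_{H^*}.
\end{equation}
The resulting action of $C^+(T)$ on $H$ exhibits $A$ as a variety of
Kuga--Satake type.
\end{Prop}

\begin{proof}
{\em Step 1: the quadratic form.} By Lemma \ref{l.hodge},
$T_\C=\C\sigma\oplus T^{1,1}\oplus\C\bar\sigma$. The real form
$e=\sigma+\bar\sigma$ is invertible. The operator $p=e^{-1}\sigma$ is
the projection of $H_\C$ onto $V$, and $e^{-1}\bar\sigma=1-p$.

Let $h\in T^{1,1}$ and put $x=e^{-1}h$. Then $x$ maps $V$ to
$\overline V$ and $\overline V$ to $V$. By Lemma \ref{l.jordan}(1),
$x^2\in e^{-1}T_\C$. As $x^2$ preserves $V$ and $\overline V$, it is a
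linear combination of $p$ and $1-p$. Its traces on $V$ and on
$\overline V$ are equal, so it is a scalar:
$$
x^2=Q(h).
$$
This defines a quadratic form $Q$ on $T^{1,1}$, which is real on real
classes. For $\eta=s\sigma+s'\bar\sigma+h$, set
$$
\eta^\dagger=s'\sigma+s\bar\sigma-h,\qquad q_0(\eta)=ss'-Q(h).
$$
Using $px=x(1-p)$, we find that
\begin{equation}\label{e.adjoint}
(e^{-1}\eta^\dagger)(e^{-1}\eta)=(e^{-1}\eta)(e^{-1}\eta^\dagger)
=q_0(\eta).
\end{equation}

It follows that $\eta$ is invertible if and only if $q_0(\eta)\ne0$.
So $q_0$ has the same zero set as the determinant, which is a rational
polynomial on $T$. Since $q_0$ has rank at least $2$, it is squarefree.
Therefore some nonzero multiple $q=\lambda q_0$ is rational. The number
$\lambda$ is real, and we choose it to be positive.

Define $\eta^\vee=\lambda e^{-1}\eta^\dagger e^{-1}$. This is
skew-symmetric and linear in $\eta$, and \eqref{e.clifford} follows
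from \eqref{e.adjoint}. If $\eta\in T$ is invertible, then
$\eta^\vee=q(\eta)\eta^{-1}$ is rational. Such elements span $T$, so
the map $\eta\mapsto\eta^\vee$ is defined over $\Q$.

\smallskip

{\em Step 2: $q$ is nondegenerate.} The radical of $q$ is rational and
is contained in $T^{1,1}$. Suppose that it contains a rational class
$h\ne0$. Then $x=e^{-1}h$ is a real operator with $x^2=0$. Because $h$
is rational of type $(1,1)$, its kernel in $H_\R=V$ is the Lie algebra
of an abelian subvariety $B\ne A$. Moreover, $h=f^*h'$ for a nonzero
class $h'$, where $f:A\to A/B$ is the projection.

The operator $x$ is self-adjoint for $e=2\operatorname{Re}\sigma$, so
the $e$-orthogonal of $\Lie B=\ker x$ is $W=\im x$. For a complex
subspace, the orthogonals with respect to $e$ and to $\sigma$ agree.
Thus $W^\perp=\Lie B\supset W$. Lemma \ref{l.isotropic} now gives
$L_y+\Lie B=V$ for general $y$, so $Y$ surjects onto $A/B$.

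Let $r=\dim A/B$, and choose a class $\gamma$ on $A/B$ such that
$h'\wedge\gamma$ is a positive volume form. For a K\"ahler form
$\omega$ on $A$, we get
$$
\int_Y h\wedge f^*\gamma\wedge\omega^{n-r}>0 .
$$
This contradicts $h\wedge[Y]=0$.

\smallskip

{\em Step 3: the signature.} In view of Step 2, it is enough to show
that $Q$ takes no negative value on real classes. We follow the
argument of \cite{Ver}. Suppose that $h$ is real and $Q(h)=-1$. Then
$x=e^{-1}h$ is a complex structure on $H_\R$ which anticommutes with
$I$, and $I'=xI$ is another complex structure. Choose an inner product
on $H_\R$ invariant under the finite group generated by $I$ and $x$.
Let $\omega$ and $\omega'$ be its K\"ahler forms for $I$ and $I'$.

The map $u=(1+x)/\sqrt2$ is an orientation-preserving isometry, and
$uIu^{-1}=I'$. It belongs to the one-parameter group generated by $x$,
so it fixes $[Y]$ by Lemma \ref{l.jordan}(2). Hence
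$$
\int_Y(\omega')^n=\int_Y\omega^n=n!\,\vol(Y).
$$
The equality case of Wirtinger's inequality shows that every $L_y$ is
stable under $I'$, and therefore under $x$. But $x$ is conjugate-linear
on $V$, so it induces an antiholomorphic map of the Grassmannian of
$n$-planes in $V$. The Gauss map $y\mapsto L_y=xL_y$ is thus both
holomorphic and antiholomorphic, so it is constant. By Lemma
\ref{l.basic}(1), this contradicts the finiteness of the stabilizer.

\smallskip

{\em Step 4: the module.} Let $\eta\in T$ act on $H\oplus H^*$ by
$\eta$ on the first summand and by $\eta^\vee$ on the second. By
\eqref{e.clifford}, this extends to an action of the Clifford algebra
of $(T,q)$. The even part preserves $H$, where a product $ab$ of two
vectors acts as $a^\vee b$. The real vectors
$$
e_1=\lambda^{-1/2}(\sigma+\bar\sigma),\qquad
e_2=i\lambda^{-1/2}(\sigma-\bar\sigma)
$$
are orthogonal, and $q(e_1)=q(e_2)=1$. Their product acts on $H_\C$ as
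$$
e_1^{-1}e_2=ip-i(1-p)=I. \qedhere
$$
\end{proof}

\begin{Cor}\label{c.power}
If $U(Y)=\C\sigma$, then $A$ is isogenous to a power of an abelian
variety whose dimension is a power of $2$.
\end{Cor}

\begin{proof}
The complex structure belongs to $C^+(T)_\R$. Hence submodules of $H$
are Hodge substructures, and isomorphic submodules are isomorphic as
Hodge structures. It therefore suffices to write $H\cong M^{\oplus k}$
for a $C^+(T)$-module $M$ whose dimension is a power of $2$.

Let $\rho=\dim T$, let $f_1,\dots,f_\rho$ be an orthogonal basis of
$T$, and put $z=f_1\cdots f_\rho$. The algebra $C^+(T)$ has dimension
$2^{\rho-1}$. It is simple unless $\rho$ is even and $z^2$ is a square
in $\Q$; in that case it is the product of two simple algebras, on
which $z$ acts by opposite scalars \cite[Ch.~V, \S2]{Lam}. The
dimension of the simple module of a simple algebra divides the
dimension of the algebra. So in the first case we can take $M$ to be
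the simple module.

Consider the second case. We have $z^2=(-1)^{\rho/2}\prod q(f_i)$, and
$\prod q(f_i)>0$ because of the signature. Thus $4$ divides $\rho$.
The vector $f_1$ anticommutes with $z$, so conjugation by $f_1$
exchanges the two simple factors. Their simple modules $M_+$ and $M_-$
consequently have the same dimension, a power of $2$. It remains to
show that they occur in $H$ equally often, or equivalently, that
$\tr(z|_H)=0$.

All the maps $f_i$ and $f_i^\vee$ are skew-symmetric. Hence the
transpose of $z|_H$ is the action on $H^*$ of $f_\rho\cdots f_1$, which
equals $z$ since $4$ divides $\rho$. So $\tr(z|_H)=\tr(z|_{H^*})$. On
the other hand, the isomorphism $f_1:H\to H^*$ anticommutes with $z$,
so $\tr(z|_H)=-\tr(z|_{H^*})$. We may therefore take
$M=M_+\oplus M_-$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}
We use induction on $\dim A$; if $A=0$ there is nothing to prove. The
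space $U(Y)$ contains $\sigma$. If it is spanned by $\sigma$, we take
$k=1$. Assertion (2) is then Proposition \ref{p.clifford}, and (3) is
Corollary \ref{c.power}.

Otherwise, Proposition \ref{p.split} gives an isogeny
$A'\times A''\to A$ from the product of two nonzero $\sigma$-orthogonal
abelian subvarieties, together with a decomposition $Y=Y'+Y''$. Here
$Y'\subset A'$ and $Y''\subset A''$ are Lagrangian for the restrictions
of $\sigma$, and they have finite stabilizers. The inductive hypothesis
applies to both. Taken together, the factors obtained for $Y'$ and for
$Y''$ satisfy (1), (2) and (3). \qed

\section{Coisotropic subvarieties with ample normal bundle}
\label{s.coisotropic}
Outside the middle degree, Lemma \ref{l.jordan} is not available. For
smooth subvarieties we can use positivity of the normal bundle
instead. Throughout this section, $A$ is an abelian variety of
dimension $g$, and $Y$ is a smooth subvariety of dimension $d$ and
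codimension $c\ge2$ whose normal bundle $N$ is ample. If $A$ is simple,
ampleness is automatic \cite[Prop.~4.1]{Har}.

Let $\PP(N^*)$ be the bundle of lines in $N^*$. The inclusion
$N^*\subset V^*\otimes\OO_Y$ induces a morphism
$$
\gamma:\PP(N^*)\to\PP(V^*).
$$
The pullback of $\OO(1)$ is ample, so $\gamma$ is finite. Both sides
have dimension $g-1$, so $\gamma$ is surjective. In other words, each
nonzero $\alpha\in V^*$ restricts to a $1$-form on $Y$ whose zero set
is finite and nonempty.

Let $U'(Y)\subset\Lambda^2V$ be the space of bivectors for which $Y$ is
coisotropic.

\begin{Prop}\label{p.nondegenerate}
Every nonzero element of $U'(Y)$ is nondegenerate. Consequently,
$\dim U'(Y)\le1$.
\end{Prop}

\begin{proof}
Suppose that $\pi\in U'(Y)$, viewed as a map $V^*\to V$, has kernel $K$
of dimension $k$, where $0<k<g$. Let
$$
Z=\{y\in Y\mid N_y^*\cap K\ne0\}.
$$
This set is nonempty because $\gamma$ is surjective. It is the locus
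where the bundle map $N^*\to(V^*/K)\otimes\OO_Y$ fails to be injective.
By the usual bound on the codimension of a determinantal locus
\cite[Ch.~14]{Ful}, either $Z=Y$ or
\begin{equation}\label{e.dimension}
\dim Z\ge d-(g-k-c+1)=k-1 .
\end{equation}

We claim that $N_y^*\subset K$ for every $y\in Z$. Choose
$0\ne\alpha\in N_y^*\cap K$, and let $f$ be a local holomorphic
function vanishing on $Y$. Since $Y$ is coisotropic, the vector field
$\pi(df)$ is tangent to $Y$. Its contraction with the closed form
$\alpha$ is zero, so its flow preserves $\alpha|_Y$. The zero set of
$\alpha|_Y$ is finite and contains $y$, so the flow fixes $y$. Thus
$df_y\in K$, which proves the claim.

The claim says that $\gamma$ maps $\PP(N^*|_Z)$ into $\PP(K)$. As
$\gamma$ is surjective, $Z\ne Y$. As $\gamma$ is finite,
$\dim Z+c-1\le k-1$. This contradicts \eqref{e.dimension}, because
$c\ge2$. The last assertion holds because the determinant has a zero on
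every pencil of bivectors.
\end{proof}

The next result combines Bott's vanishing argument \cite{Bot} with the
following theorem of Bloch and Gieseker (\cite{BG}; see also
\cite[\S7.1]{Laz}). If $E$ is an ample bundle of rank $r$ on a smooth
projective variety of dimension $d$, then multiplication by $c_r(E)$ is
injective on $H^i(-,\C)$ for $i\le d-r$.

\begin{Prop}\label{p.bound}
If $U'(Y)\ne0$, then $4c\ge g+4$.
\end{Prop}

\begin{proof}
By Proposition \ref{p.nondegenerate}, $Y$ is coisotropic for the
inverse of a symplectic form $\sigma$. Write $g=2c+2m$, so that
$d=c+2m$. We must show that $c\ge m+2$.

The kernel $F\subset TY$ of the closed form $\sigma|_Y$ is an
integrable subbundle, isomorphic to $N^*$. The quotient $G=TY/F$ has
rank $2m$, and $\sigma|_Y$ is a nondegenerate section of
$\Lambda^2G^*$. The filtration $F\subset TY\subset V\otimes\OO_Y$ gives
$$
c(N)\,c(N^*)=c(G)^{-1}.
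$$
Taking the terms of degree $2c$, we see that $c_c(N)^2$ is a polynomial
in the Chern classes of $G$.

The Lie bracket defines a holomorphic connection on $G$ along $F$. So
the Atiyah class of $G$ comes from $H^1(Y,G^*\otimes\End G)$. It
follows that $c_c(N)^2$ lies in the image of
$$
H^{2c}(Y,\Lambda^{2c}G^*)\to H^{2c}(Y,\Omega_Y^{2c}).
$$

Suppose that $c\le m+1$, and put $j=m+1-c$. Then $0\le j<m$, so
$\sigma^j|_Y$ is a nonzero class in $H^{2j}(Y,\C)$. Its product with
$c_c(N)^2$ comes from $H^{2c}(Y,\Lambda^{2m+2}G^*)$, which is zero.
However, $c_c(N)^2$ is the top Chern class of the ample bundle
$N\oplus N$, and
$$
2j=2m+2-2c\le2m-c=d-2c .
$$
This contradicts the theorem of Bloch and Gieseker.
\end{proof}

\begin{Lemma}\label{l.contraction}
Let $T'\subset\Lambda^2H$ be the Hodge substructure of bivectors whose
contraction with $[Y]$ is zero. Then $T'_\C\cap\Lambda^2V=U'(Y)$.
\end{Lemma}

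\begin{proof}
Fix a Hermitian metric on $V$, and let $\nu_y$ be a unit vector in the
line $\Lambda^cN_y^*\subset\Lambda^cV^*$. Up to a nonzero constant,
$$
[Y]=\int_Y\nu_y\wedge\bar\nu_y\;d\!\vol(y),
$$
as one sees by pairing both sides with invariant $(d,d)$-forms.

For $\pi\in\Lambda^2V$, write $\iota_\pi$ for contraction. Since
$c\ge2$, we have $\iota_\pi\nu_y=0$ exactly when $\pi$ vanishes on
$N_y^*$. Hence $\pi\in U'(Y)$ implies $\iota_\pi[Y]=0$. Conversely, if
$\iota_\pi[Y]=0$, then contracting with $\bar\pi$ gives
$$
\int_Y\iota_\pi\nu_y\wedge\overline{\iota_\pi\nu_y}\;d\!\vol(y)=0 .
$$
Taking the trace with respect to the metric, we get
$\int_Y|\iota_\pi\nu_y|^2\,d\!\vol=0$. Thus $\pi\in U'(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.coisotropic}]
The normal bundle of $Y$ is ample. Propositions \ref{p.nondegenerate}
and \ref{p.bound} show that $\pi$ is nondegenerate, that it spans
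$U'(Y)$, and that $4c\ge g+4$. By Lemma \ref{l.contraction}, the Hodge
structure $T'$ satisfies the hypothesis of Theorem \ref{t.hodge} below.
Therefore $g$ is a power of $2$.
\end{proof}

\section{Lagrangian subvarieties in powers of a surface}
\label{s.examples}
This section supplies the existence statement in Corollary \ref{c.odd}.
The examples are symplectic reductions of products of curves, a
construction of the kind used in \cite{BT}. The point to be checked is
that they are indecomposable.

\begin{Prop}\label{p.examples}
Let $B$ be an abelian surface and let $n\ge1$. Every abelian variety
isogenous to $B^n$ contains an indecomposable Lagrangian subvariety.
\end{Prop}

\begin{proof}
Let $P=\Lie B$, and fix a symplectic form $\tau$ on $P$. Identify $B^n$
with the kernel $A$ of the sum map $B^{n+1}\to B$. Then $V=P\otimes M$,
where $M\subset\C^{n+1}$ consists of the vectors with coordinate sum
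zero. The standard symmetric form is nondegenerate on $M$, so
$\sigma(u,u')=\sum_i\tau(u_i,u_i')$ is symplectic on $V$.

Choose a smooth ample curve $C\subset B$. Define
$$
\phi:C^{n+2}\to B^{n+1},\qquad
(x_0,\dots,x_{n+1})\mapsto(x_1-x_0,\dots,x_{n+1}-x_0),
$$
and let $s:C^{n+2}\to B$ be its composition with the sum map. Write
$\ell_i\subset P$ for the tangent line to $C$ at $x_i$. Let
$\Omega\subset C^{n+2}$ be the Zariski open set where the lines
$\ell_0,\dots,\ell_{n+1}$ are not all equal. The Gauss map of $C$ is
surjective, so every such collection of lines occurs.

On $\Omega$, the map $\phi$ is an immersion and $s$ is a submersion.
Each $x\in\Omega$ therefore lies on a unique irreducible component of
the fiber of $s$, and this component has dimension $n$. A suitable
translate of its image under $\phi$ is an $n$-dimensional subvariety
$Y_x\subset A$. It has a smooth branch with tangent space
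$$
L(x)=\Bigl\{(w_1-w_0,\dots,w_{n+1}-w_0)\Bigm|
w_i\in\ell_i,\ \sum_{i\ge1}w_i=(n+1)w_0\Bigr\}.
$$
For two vectors in this space,
$$
\sum_{i\ge1}\tau(w_i-w_0,w_i'-w_0')
=-\tau\Bigl(\sum_{i\ge1}w_i,\,w_0'\Bigr)
-\tau\Bigl(w_0,\,\sum_{i\ge1}w_i'\Bigr)=0 .
$$
This holds at every point of $\Omega$, so each $Y_x$ is Lagrangian.

We claim that the spaces $L(x)$, for $x\in\Omega$, have intersection
zero, and that an endomorphism $R$ of $V$ preserving all of them is a
scalar. First take $\ell_0=\dots=\ell_n=\ell$ and $\ell_{n+1}\ne\ell$.
Then $L(x)=\ell\otimes M$. Varying $\ell$ proves the first part of the
claim, and shows that $R=1\otimes R'$ for some $R'\in\End M$.

Next, let $\delta_1,\dots,\delta_{n+1}$ be the standard basis of
$\C^{n+1}$. Given $1\le i<j\le n+1$, take $\ell_i=\ell_j=\ell'$, and
take all the other lines equal to some $\ell\ne\ell'$. The relation
defining $L(x)$ forces $w_i+w_j=0$, and
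$$
L(x)\cap(\ell'\otimes M)=\ell'\otimes(\delta_i-\delta_j).
$$
So all the vectors $\delta_i-\delta_j$ are eigenvectors of $R'$. The
relations
$(\delta_i-\delta_j)+(\delta_j-\delta_k)=\delta_i-\delta_k$ show that
their eigenvalues are equal. This proves the claim.

The variety $A$ has countably many abelian subvarieties, and
$\End(A)\otimes\Q$ has countably many idempotents. By the claim, we can
choose $x\in\Omega$ such that $L(x)$ contains the Lie algebra of no
nonzero abelian subvariety and is preserved by no idempotent other than
$0$ and $1$. The first property implies that $Y_x$ has finite
stabilizer. If $Y_x=Y_1+Y_2$ were a decomposition, the idempotent
projecting onto $A_1$ along $A_2$ would preserve the general tangent
space of $Y_x$. By continuity it would preserve $L(x)$, contrary to the
second property. Thus $Y_x$ is indecomposable. The same reasoning
applies to the image of $Y_x$ under any isogeny.
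\end{proof}

\begin{proof}[Proof of Corollary \ref{c.odd}]
One implication is Proposition \ref{p.examples}. For the other, suppose
that $A$ contains an indecomposable Lagrangian subvariety. Then $k=1$
in Theorem \ref{t.main}, so $A$ is isogenous to a power of an abelian
variety $B_0$ whose dimension is a power of $2$. This dimension divides
$2n$, and $n$ is odd, so it is $1$ or $2$. Accordingly, take
$B=B_0\times B_0$ or $B=B_0$.
\end{proof}

\section{Appendix: Hodge structures of K3 type}\label{s.appendix}
We prove here the result on Hodge structures used in Section
\ref{s.coisotropic}. It is related to the results of \cite{GV} and
\cite{Cha}. No assumption is made on the Mumford--Tate group of $T$.

\begin{Thm}\label{t.hodge}
Let $A$ be a simple abelian variety, and let $T\subset\Lambda^2H$ be a
Hodge substructure. Suppose that $T_\C\cap\Lambda^2V$ is spanned by a
nondegenerate bivector $\pi$. Then $\dim A$ is a power of $2$.
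\end{Thm}

Let $\mu:\C^*\to GL(H_\C)$ act by $z$ on $V$ and by $z^{-1}$ on
$\overline V$. The Hodge group $G$ is the smallest algebraic subgroup
of $GL(H)$, defined over $\Q$, through which $\mu$ factors. It is
connected and reductive, and in any tensor power of $H$ the
$G$-submodules are the Hodge substructures. These are all self-dual,
because they are polarizable (see \cite[Ch.~17]{BL}).

Choose a maximal torus $D\subset G$ defined over $\Q$, and a
cocharacter $\mu_0$ of $D_\C$ conjugate to $\mu$. Let $\Gamma$ be the
group of automorphisms of the character lattice of $D_\C$ generated by
the Weyl group and the Galois group. It preserves the weight
multiplicities of every representation of $G$ defined over $\Q$. The
following fact is well known.

\begin{Lemma}\label{l.span}
The orbit $\Gamma\mu_0$ spans the rational cocharacter space of $D_\C$.
\end{Lemma}

\begin{proof}
The span is stable under the Weyl group. Hence it is the sum of a
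central subspace and the cocharacter spaces of some of the simple
factors of $G_\C$. It therefore belongs to a connected normal subgroup
of $G_\C$, which is defined over $\Q$ because the span is Galois
stable. This subgroup contains the image of every conjugate of $\mu_0$,
so it is all of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hodge}]
We first show that the weights of $H_\C$ are the vertices of a cube.
For a character $a$ of $D_\C$, let $m(a)$ be its multiplicity in
$H_\C$. Say that a cocharacter $\nu$ is \emph{paired} with a weight
$\chi$ of $T_\C$ if the following conditions hold.
\begin{enumerate}
\item[(i)] We have $\langle\nu,a\rangle=\pm1$ for every weight $a$ of
$H_\C$.
\item[(ii)] We have $\langle\nu,\chi\rangle=2$, and $\nu$ vanishes on
every weight of $T_\C$ other than $\pm\chi$.
\item[(iii)] We have $m(a)=m(a-\chi)$ for every character $a$ with
$\langle\nu,a\rangle=1$.
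\end{enumerate}

The cocharacter $\mu_0$ is paired with some weight. Indeed, (i) is
clear. The weights of $\mu_0$ on $T_\C$ lie in $\{2,0,-2\}$, and by
hypothesis the space of weight $2$ is a line. The torus $D$ acts on
this line by a character $\chi$, and (ii) follows because $T$ is
self-dual. A polarization embeds $T$ equivariantly in $\End H$, and
$\pi$ becomes an endomorphism mapping $\overline V$ isomorphically onto
$V$. So a vector of weight $\chi$ in $T_\C$ maps the space of
$\mu_0$-weight $-1$ in $H_\C$ isomorphically onto the space of weight
$1$. This gives (iii).

The conditions are invariant under $\Gamma$, so every element of
$\Gamma\mu_0$ is paired with some weight. If $\nu$ is paired with
$\chi$, then $-\nu$ is paired with $-\chi$. Moreover, $\chi$ determines
$\nu$: by (i)--(iii), a weight $a$ of $H_\C$ satisfies
$\langle\nu,a\rangle=1$ exactly when $a-\chi$ is also a weight, and the
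weights of $H_\C$ generate the character lattice.

Choose representatives $\nu_1,\dots,\nu_r$ for $\Gamma\mu_0$ up to
sign, paired with $\chi_1,\dots,\chi_r$. By the preceding paragraph,
$\chi_i\ne\pm\chi_j$ for $i\ne j$. Hence
$\langle\nu_i,\chi_j\rangle=2\delta_{ij}$. Together with Lemma
\ref{l.span}, this shows that the $\nu_i$ form a basis of the rational
cocharacter space. By (i), each weight of $H_\C$ has the form
$$
\tfrac12(\pm\chi_1\pm\dots\pm\chi_r).
$$
By (iii), changing one sign does not change the multiplicity. So the
weights are exactly the $2^r$ vertices of this cube.

Since $A$ is simple, $H$ is irreducible over $\Q$. Let $W_1,\dots,W_f$
be the distinct irreducible representations occurring in $H_\C$. They
are Galois conjugate, so they have a common dimension $w$. A weight of
$W_j$ lies in the convex hull of the Weyl orbit of its highest weight.
Being a vertex of the cube, it must belong to that orbit, and so it has
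multiplicity one in $W_j$. Different $W_j$ give disjoint orbits.
Therefore
$$
fw=2^r .
$$

Finally, let $\mathcal A\subset\End H$ be the $\Q$-algebra generated by
$G(\Q)$. It is a simple algebra, with simple module $H$, so
$\dim_\Q H$ divides $\dim_\Q\mathcal A$. Since $G(\Q)$ is Zariski dense
in $G$, we have $\mathcal A\otimes\C=\prod_j\End W_j$. Thus
$\dim_\Q\mathcal A=fw^2$ is a power of $2$, and so is
$\dim_\Q H=2\dim A$.
\end{proof}

\begin{Rem}
This gives a proof of Theorem \ref{t.simple} which avoids Clifford
algebras. If $A$ is simple and $Y$ is Lagrangian, then
$U(Y)=\C\sigma$ by Proposition \ref{p.split}. A polarization identifies
the Hodge structure $T$ of Lemma \ref{l.hodge}, up to a Tate twist,
with a substructure of $\Lambda^2H$ to which Theorem \ref{t.hodge}
applies.
\end{Rem}

\end{document}
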